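\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\Qb}{\overline{\Q}_p}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{$\cL$-invariants, hypergeometric $\varphi$-modules, and non-vanishing in almost all weights}
\author{Claude}
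\date{Autonomous unpublished manuscript}
\begin{abstract}
Fix a prime $p$ and a tame level $N$. We prove that, for all even $k$ outside a set of logarithmic density zero, every $p$-new eigenform of weight $k$ on $\Gamma_0(Np)$ has non-zero Fontaine-Mazur $\cL$-invariant. More precisely, all these $\cL$-invariants have $p$-adic absolute value at least $k^{1-o(1)}$. The proof describes $p$-adic limits of semi-stable representations of growing weight by hypergeometric $\varphi$-modules.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $p$ be a prime number, $N\geq 1$ an integer prime to $p$, and $v$ the valuation on $\Qb$ with $v(p)=1$. For an even integer $k\geq 4$, let $\cF_k$ be the set of newforms of weight $k$ on $\Gamma_0(Mp)$, $M\mid N$, with coefficients in $\Qb$. The $p$-adic Galois representation of $f\in\cF_k$ is semi-stable non-crystalline at $p$ \cite{Sa}, and the position of its Hodge filtration is the Fontaine-Mazur invariant $\cL(f)\in\Qb$ \cite{Ma}. This number is the constant in the exceptional zero formula of Mazur-Tate-Teitelbaum.

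It is conjectured that $\cL(f)\neq 0$ (cf.\ Greenberg \cite{Gr} in the ordinary setting). For weight two forms attached to elliptic curves over $\Q$, this follows from the transcendence of the Tate period \cite{BDGP}. No such argument is known in higher weight. There, Bergdall and Pollack \cite{BP} conjectured a distribution law for $v(\cL(f))/k$. An \cite{An} proved it for $p\geq 11$ and for residual representations that are irreducible, locally reducible and very generic. In that case An determines $v(\cL(f))$ for all but $O(\log k)$ forms in each weight. The remaining forms satisfy $v(\cL(f))\geq-\log_pk-O(1)$, where $\log_p$ is the real logarithm to base $p$, and the method does not show that their $\cL$-invariants are non-zero.

In this paper we treat \emph{all} the forms of a given weight, for almost all weights, with no hypothesis on $p$, $N$ or the residual representation. Recall that the upper logarithmic density of a set $S$ of positive integers is $\limsup_X(\log X)^{-1}\sum_{k\in S,\,k\leq X}1/k$.

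\begin{theorem}[cf.\ Thm.\ref{thm:main}]\label{thm:intro}
Let $\omega(k)$ be any function tending to $+\infty$. For all even $k$ outside a set of logarithmic density zero, every $f\in\cF_k$ satisfies
\[
v(\cL(f))\leq-\log_pk+\omega(k).
\]
\end{theorem}

In these weights, the forms left open in \cite{An} therefore have $v(\cL(f))=-\log_pk+O(\omega(k))$. Combining the theorem with the formula $\cL(f)=-2a_p'(k)/a_p(k)$ \cite{Co1}, and with the exceptional zero formula proved by Stevens and by Kato-Kurihara-Tsuji (see \cite{Co3}), we get:

\begin{corollary}
For all even $k$ outside a set of logarithmic density zero, and all $f\in\cF_k$:
\begin{enumerate}
\item $\cL(f)$ is not a $p$-adic integer, and in particular $\cL(f)\neq0$;
\item the $U_p$-eigenvalue of the Coleman family through $f$ has non-zero derivative at $f$;
\item if $a_p(f)=p^{k/2-1}$ and $L(f,k/2)\neq0$, the trivial zero of $L_p(f,s)$ at $s=k/2$ is simple.
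\end{enumerate}
\end{corollary}

We do not prove the conjecture in every weight. Nor do we obtain natural density, since the proof averages over an auxiliary integer of size $\log k$.

The main ingredient is local. Let $G_\infty$ be the absolute Galois group of $\Q_p(p^{1/p^\infty})$. From the Gauss hypergeometric equation we construct $2$-dimensional representations $V(\nu,\alpha,\lambda)$ of $G_\infty$, for almost all $(\nu,\alpha)\in\Z_p^2$ and all $\lambda\in\Qb^\times$. Write $k=2n+2$ and $H_n=1+\frac12+\dots+\frac1n$. To an integer $a$ close to $(\log_pn)/(p-1)$ we attach a number $\lambda(n,a)$, which is $H_n$ times an explicit factor.

\begin{theorem}[cf.\ Thm.\ref{thm:limit}]\label{thm:intro2}
Let $(n,a)$ run through good pairs (Def.\ref{def:good}) with $n\to\infty$, such that $(n,a,\lambda(n,a))$ tends $p$-adically to $(\nu,\alpha,\lambda)$, where $1,\nu,\alpha$ are linearly independent over $\Q$. Suppose $\cL_n/H_n\to0$. Then, along a subsequence, the traces on $G_\infty$ of the (suitably twisted) semi-stable representations of weight $2n+2$ and invariant $\cL_n$ converge to the trace of $V(\nu,\alpha,\pm\lambda)$.
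\end{theorem}

The limit does not depend on the $\cL_n$. Thus newforms with small $\cL$-invariants force some $V(\nu,\alpha,\lambda)$ to come from a point of a Hecke algebra. These points form a space of dimension at most $2$, while there are three parameters. The parameters vary independently enough to conclude: $\nu$ is read from the last base $p$ digits of $n$, $\alpha$ from the number of digits, and $\lambda$ depends on the first digits through $H_n$.

The number $H_{k/2-1}$ already appears in the reductions computed by Breuil and M\'ezard \cite{BM} in small weight. Explicit $\varphi$-modules of semi-stable representations were used by Bergdall, Levin and Liu \cite{BLL} for very large $\cL$. Taking limits of eigenforms in a deformation space to exclude a local coincidence is the strategy of Calegari and Sardari \cite{CS} for the condition $a_p=0$.

In \S\ref{sec:glue} we recall how gluing matrices give representations of $G_\infty$. We construct $V(\nu,\alpha,\lambda)$ in \S\ref{sec:hyp} and prove Thm.\ref{thm:intro2} in \S\ref{sec:st}. In \S\ref{sec:harm} we study the distribution of the parameters. Modular forms enter only in \S\ref{sec:glob}, where we prove Thm.\ref{thm:intro}.

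\section{Gluing matrices}\label{sec:glue}
In this section we fix notation and collect standard facts. Let $|\cdot|=p^{-v(\cdot)}$, let $G_p$ be the absolute Galois group of $\Q_p$, and let $\chi$ be the cyclotomic character. The letter $E$ denotes a finite extension of $\Q_p$.

Let $u$ be a variable, and $\varphi$ the $E$-linear substitution $u\mapsto u^p$. For an interval $I\subset(0,\infty)$, let $\cA_I$ be the annulus $v(u)\in I$. Put
\[
z=u/p,\qquad z_m=\varphi^m(z)=u^{p^m}/p,\qquad \theta=z\frac{d}{dz},\qquad r_0=\frac{p+1}{2p},\qquad I_0=[r_0,pr_0].
\]
The interval $I_0$ contains $1$ and no other power of $p$. The boundary circles of $\cA_{I_0}$ are
\[
C_\infty:\ v(z)=-\frac{p-1}{2p},\qquad\qquad C_0:\ v(z)=\frac{p-1}{2},
\]
and $\varphi$ maps functions on $C_0$ isometrically to functions on $C_\infty$.

\subsection{Vector bundles}
Let $B_I$ be the Banach algebra of functions on the part $v([p^\flat])/v(p)\in I$ of $\operatorname{Spa}W(\mathcal O_{\mathbb C_p^\flat})$. The group $G_\infty$ acts on it by isometries, and $u\mapsto[p^\flat]$ sends functions on $\cA_I$ to invariant elements. The Fargues-Fontaine curve \cite{FF} is obtained from the part $I=I_0$ by identifying its two boundary circles by $\varphi$. Its distinguished point is the simple zero of $z-1$.

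A \emph{gluing matrix} over $E$ is an invertible $2\times2$ matrix $A$ of analytic functions on $C_\infty$ with coefficients in $E$. It defines a $G_\infty$-equivariant vector bundle on the curve, whose cohomology is computed by
\[
d_A:(B_{I_0}\otimes E)^2\longrightarrow(B_{[r_0,r_0]}\otimes E)^2,\qquad w\mapsto w-A\varphi(w).
\]
Put $V(A)=\ker d_A$. If $g$ is an invertible matrix on $\cA_{I_0}$, then $V(A)\cong V(g^{-1}A\varphi(g))$. We call $A$ \emph{\'etale} if $d_A$ is surjective and $\dim_EV(A)=2$. We then write $\tau_A$ for the trace of $G_\infty$ on $V(A)$.

\begin{lemma}\label{lem:pert}
Let $A$ be an \'etale gluing matrix over $\Q_p$. There is $c>0$ such that, for every $E$ and every matrix $\Delta$ on $C_\infty$ over $E$ with $\|\Delta\|\leq c$, the matrix $A+\Delta$ is \'etale and
\[
|\tau_{A+\Delta}(g)-\tau_A(g)|\leq\|\Delta\|/c\qquad(g\in G_\infty).
\]
If such a $\Delta$ depends analytically on a parameter in a closed disc, so does each $\tau_{A+\Delta}(g)$.
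\end{lemma}
\begin{proof}
A surjection of $\Q_p$-Banach spaces splits. Choose a continuous section $S$ of $d_A$, and let $\pi=1-Sd_A$ be the projector onto $V(A)$. Then $d_{A+\Delta}=d_AU$ with $U=1-S\Delta\varphi$, which is invertible by a geometric series when $\Delta$ is small. So $d_{A+\Delta}$ is surjective with kernel $U^{-1}(V(A)\otimes E)$, and $\tau_{A+\Delta}(g)$ is the trace of $\pi UgU^{-1}$ on $V(A)\otimes E$. The lemma follows, since $g$ is an isometry.
\end{proof}

\subsection{$\varphi$-modules}\label{sec:phi}
Let $\cR_E$ be the Robba ring in the variable $u$. We use the following facts.
\begin{itemize}
\item[(a)] A $\varphi$-module of rank $2$ and degree $0$ is either \'etale or has a saturated rank $1$ submodule of negative slope. If $M_1\to M_2$ is a non-zero map of rank $1$ $\varphi$-modules, then $\operatorname{slope}M_1\geq\operatorname{slope}M_2$, with equality only for an isomorphism \cite[\S1.4, Thm.1.7.1]{Ke}.
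\item[(b)] The functor $M\mapsto V(M)$ from \'etale $\varphi$-modules to $E$-representations of $G_\infty$ is fully faithful, and its image is stable under subobjects. Indeed, it is inverse to the functor of overconvergent periods, and the latter form a field (cf.\ \cite[\S1.6]{Ke}, \cite{GP}).
\item[(c)] The bundle on the Fargues-Fontaine curve attached to an \'etale $M$ is $V(M)\otimes\mathcal O$. It has $H^0=V(M)$ and $H^1=0$ \cite{FF}.
\end{itemize}

\section{Hypergeometric $\varphi$-modules}\label{sec:hyp}
In this section we construct the limit representations, and show that they essentially determine their parameters.

Put $(x)_m=x(x+1)\cdots(x+m-1)$. For $x\in\Z_p$ and $m\geq 1$, counting multiples of each power of $p$ gives
\begin{equation}\label{eq:poch}
v(m!)\leq v((x)_m)\leq v(m!)+\max_{0\leq i<m}v(x+i).
\end{equation}

\begin{definition}
A pair $(\nu,\alpha)\in\Z_p^2$ is called generic if $1,\nu,\alpha$ are linearly independent over $\Q$, and there is $K$ such that $v(2p\alpha+i)\leq K+\sqrt{|i|_\infty}$ for all $i\in\Z$.
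\end{definition}

Fix a generic pair and put $\beta=p\alpha$. Consider the equation
\begin{equation}\label{eq:ode}
(\theta^2-\alpha^2)f=z\big((\theta-\nu)^2-\beta^2\big)f,
\end{equation}
and the series
\[
h_\nu(\gamma,\delta;z)=\sum_{m\geq0}\frac{(\gamma-\nu-\delta)_m(\gamma-\nu+\delta)_m}{m!\,(1+2\gamma)_m}z^m.
\]
The formal solutions of \eqref{eq:ode} are $z^\gamma h_\nu(\gamma,\beta;z)$, $\gamma=\pm\alpha$, at $0$, and $z^{\nu-\gamma}h_\nu(\gamma,\alpha;1/z)$, $\gamma=\pm\beta$, at $\infty$. By \eqref{eq:poch}, the $m$-th coefficient of each of the four series has absolute value at most
\begin{equation}\label{eq:coef}
\max_{1\leq j\leq m}p^{v(j+2\gamma)}\leq p^{K+\sqrt{pm}}.
\end{equation}
So the series converge on the open unit disc.

Write $\mathbf w(f)$ for the row $(f,(z-1)\theta f)$. Let $Q$ (on $|z|<1$) and $P$ (on $|z|>1$) be the matrices with rows
\begin{align*}
Q:&\quad(1-z)^{-\nu-1}z^{-\gamma}\,\mathbf w\big(z^\gamma h_\nu(\gamma,\beta;z)\big),&&\gamma=-\alpha,\ \alpha,\\
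P:&\quad(1-1/z)^{-\nu-1}z^{\gamma-\nu-1}\,\mathbf w\big(z^{\nu-\gamma}h_\nu(\gamma,\alpha;1/z)\big),&&\gamma=-\beta,\ \beta.
\end{align*}
The non-integral powers of $z$ cancel. From \eqref{eq:ode} one gets
\begin{equation}\label{eq:conn}
\theta Q+\diag(-\alpha,\alpha)Q=Q\Theta,\qquad\theta P+\diag(\beta,-\beta)P=P\Theta,
\end{equation}
where
\[
\Theta(z)=\frac1{z-1}\mat{-(\nu+1)z}{-(z-1)\big(\alpha^2+(\nu^2-\beta^2)z\big)}{1}{\nu z}.
\]
The residue of $\Theta\,dz/z$ at $z=1$ has eigenvalues $\nu$ and $-\nu-1$. Taking traces in \eqref{eq:conn} and looking at leading terms gives $\det Q=2\alpha/(z-1)$ and $\det P=-2\beta/(z-1)$.

For $\lambda\in E^\times$, define on $\cA_{(1/p,1)}$
\[
A(\nu,\alpha,\lambda)=P(z)^{-1}\Lambda_\lambda Q(z_1),\qquad\Lambda_\lambda=\mat0\lambda{p^2/\lambda}0.
\]
Its determinant is $p(z-1)/(z_1-1)$. Put $V(\nu,\alpha,\lambda)=V(A(\nu,\alpha,\lambda))$.

\begin{proposition}\label{prop:hyp}
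Let $(\nu,\alpha)$, $(\nu,\alpha')$ be generic, and $\lambda,\lambda'\in E^\times$.
\begin{enumerate}
\item $A(\nu,\alpha,\lambda)$ is \'etale, and $V(\nu,\alpha,\lambda)$ is absolutely irreducible. Denote its trace by $\tau(\nu,\alpha,\lambda)$.
\item If $\tau(\nu,\alpha,\lambda)=\tau(\nu,\alpha',\lambda')$, then $\alpha'\in\pm\alpha+\Q$. If moreover $\alpha'=\alpha$, then $\lambda'=\pm\lambda$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may enlarge $E$ freely. Put $A=A(\nu,\alpha,\lambda)$ and $U_m=\cA_{(p^{-m-1},p^{-m+1})}$ for $m\geq 0$. Glue the trivial bundles of rank $2$ on the $U_m$ by $w_m=\varphi^m(A)w_{m+1}$, and define Frobenius by $(w_m)\mapsto(\varphi(w_{m-1}))$. Vector bundles on open annuli over $E$ are free, so we get a $\varphi$-module $M$ over $\cR_E$. Its bundle on the Fargues-Fontaine curve is the one defined by $A$.

Let $\Omega$ be the $\varphi$-module of $1$-forms with at most simple poles at the points $z_m=1$. The bases $dz_m/(z_m(z_m-1))$ show that $\Omega\cong\det M$. On the generator $\prod_{m\geq0}(1-z_m)^{-1}du/u$, Frobenius acts by $p-u$. So $\Omega$ is \'etale, and $V(\Omega)=\chi^{-1}$, which has infinite order on $G_\infty$.

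Since $\Lambda_\lambda\diag(-p\alpha,p\alpha)=\diag(\beta,-\beta)\Lambda_\lambda$, \eqref{eq:conn} shows that the connections $d+\Theta(z_m)dz_m/z_m$ on the $U_m$ glue. We get a connection $\nabla:M\to M\otimes\Omega$ commuting with $\varphi$.

\textbf{Step 1:} \emph{no line subbundle of $M|_{U_m}$ is horizontal.}
Otherwise $\nabla w=w\otimes\eta$ for a nowhere vanishing column $w$ and a meromorphic form $\eta$. The form $\eta$ has at most simple poles, at the points $z_m=1$, with residues in $\{\nu,-\nu-1\}$. On $|z_m|>1$, let $f$ be a non-zero coordinate of $P(z_m)w$. By \eqref{eq:conn}, $\eta=df/f\pm p^m\beta\,du/u$. So the residue of $\eta$ along a circle in this region lies in $\pm p^m\beta+\Z$. In the same way, its residue along a circle in $|z_m|<1$ lies in $\pm p^m\alpha+\Z$. The residue theorem gives $p^m(p\pm1)\alpha\in\Z\nu+\Z$, contrary to genericity.

\textbf{Step 2:} \emph{$M$ has no saturated rank $1$ $\varphi$-submodule $M_1$ of slope $\leq0$.}
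We use the second fundamental form, as in \cite[\S1.3]{Ki}. The map $M_1\to(M/M_1)\otimes\Omega$ induced by $\nabla$ is linear and $\varphi$-equivariant, and it is non-zero by Step 1. By \S\ref{sec:phi}(a), $M_1$ has slope $0$ and the map is an isomorphism. So every such $M_1$ satisfies
\begin{equation}\label{eq:square}
M_1^{\otimes2}\cong\det M\otimes\Omega\cong\Omega^{\otimes2}.
\end{equation}
In particular, the connection on $(\det M)^{\otimes 2}$ induces a connection $\nabla_1:M_1\to M_1\otimes\Omega$ commuting with $\varphi$. Then $\nabla-\nabla_1$ is a split injection of $\varphi$-modules $M_1\to M\otimes\Omega$. Hence $M_1\otimes\Omega^{-1}$ is another saturated submodule of $M$ of slope $0$. Its square is trivial, which contradicts \eqref{eq:square} for this submodule.

Part (1) follows from Step 2 and \S\ref{sec:phi}.

\textbf{Step 3.} Suppose the traces are equal. By (1) and \S\ref{sec:phi}(b), there is an isomorphism $C:M\to M'$ of the two $\varphi$-modules. It is horizontal, since $C^{-1}\nabla'C-\nabla$ lies in
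\[
\Hom_\varphi(M,M\otimes\Omega)=\Hom_{G_\infty}\big(V(M),V(M)\otimes\chi^{-1}\big),
\]
which vanishes by irreducibility and comparison of determinants. For large $m$, $C$ is given by a matrix $C_m$ on $U_m$. On $|z_m|<1$, a non-zero entry $f$ of $Q'(z_m)C_mQ(z_m)^{-1}$ satisfies $u\,df/du=p^m(\pm\alpha\pm\alpha')f$. As $f$ is a Laurent series in $u$, we get $\alpha'\in\pm\alpha+\Q$.

If $\alpha'=\alpha$, then $C_m$ is a horizontal automorphism of a single connection on $U_m$. Its eigenvalues are constant, so it is a scalar by Step 1. The gluing relations then show that $\Lambda_\lambda$ and $\Lambda_{\lambda'}$ are proportional, that is, $\lambda'=\pm\lambda$.
\end{proof}

\section{Semi-stable representations of large weight}\label{sec:st}
Let $n\geq1$, $\cL\in E$ and $\epsilon=\pm1$. Let $D=Ee_1\oplus Ee_2$ be the filtered $(\varphi,N)$-module with
\[
\varphi e_1=\epsilon p^{n+1}e_1,\qquad\varphi e_2=\epsilon p^ne_2,\qquad Ne_1=e_2,\qquad Ne_2=0,
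\]
whose filtration jumps in degrees $0$ and $2n+1$, with $\Fil^{2n+1}D=E(e_1+\cL e_2)$. Put $V_{n,\cL,\epsilon}=V_{\rm st}(D)\otimes\chi^n$.

For an integer $a\geq1$ we always write $b=pa$. When $a+b\leq n$, put
\[
\Gamma(n,a)=\frac{(n+a+b)!}{(n-a-b)!\,(2a)!\,(2b-1)!},\qquad\lambda(n,a)=2(p+1)\,p^{(p-1)a}\,\Gamma(n,a)\,H_n.
\]

\begin{definition}\label{def:good}
Let $K>0$. A pair of positive integers $(n,a)$ is called $K$-good if
\begin{itemize}
\item[(G1)] $v(2b+i)\leq K+\sqrt{|i|_\infty}$ for all integers $i\neq-2b$;
\item[(G2)] $v(n+j)\leq a^{1/3}$ for $-9b\leq j\leq9b$ (in particular $n>9b$);
\item[(G3)] $v(H_n)\leq K-\log_pn$;
\item[(G4)] $-K\leq v(\lambda(n,a))\leq K$.
\end{itemize}
\end{definition}

In this section, implied constants depend only on $p$ and $K$. For a $K$-good pair, \eqref{eq:poch} and (G2) give
\begin{equation}\label{eq:fact}
v((n+j)!)=v(n!)+\frac j{p-1}+O(a^{1/3})\qquad(-a-b\leq j\leq a+b).
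\end{equation}
Hence $v(\Gamma(n,a))=O(a^{1/3})$. Since always $v(H_n)\geq-\log_pn$, (G3) and (G4) give
\begin{equation}\label{eq:size}
\log_pn=(p-1)a+O(a^{1/3}).
\end{equation}

\begin{theorem}\label{thm:limit}
Fix $K$. Consider a sequence of quadruples $(n,a,\cL,\epsilon)$, with $(n,a)$ $K$-good and $\cL\in\Qb$, such that $n\to\infty$ and $|\cL/H_n|\to0$. Suppose $(n,a,\lambda(n,a))\to(\nu,\alpha,\lambda)$ in $\Z_p^2\times\Q_p^\times$, with $1,\nu,\alpha$ linearly independent over $\Q$. Then $(\nu,\alpha)$ is generic, and along a subsequence the trace of $V_{n,\cL,\epsilon}$ converges uniformly on $G_\infty$ to $\tau(\nu,\alpha,\lambda)$ or to $\tau(\nu,\alpha,-\lambda)$.
\end{theorem}

By \eqref{eq:size} we have $a\to\infty$, so genericity follows from (G1). The proof of the convergence occupies the rest of the section.

\subsection{Pad\'e approximants}
We use the classical construction of Pad\'e approximants of the logarithm by partial fractions. Put
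\[
\Phi(s)=\prod_{i=-a}^{n+b}(s-i)^{-1}\prod_{i=a}^{n-b}(s-i)^{-1}=\sum_{i=-a}^{n+b}\frac{x_i}{s-i}+\sum_{i=a}^{n-b}\frac{y_i}{(s-i)^2},
\]
and $x=\sum x_iz^i$, $y=\sum y_iz^i$. The sum of the residues of $\Phi(s)z^s$ is $F=x+y\log z$. Since $\Phi$ has degree $-2n-2$, $F$ vanishes to order $2n+1$ at $z=1$. The substitution $s\mapsto n-s$ exchanges $a$ and $b$, so
\begin{equation}\label{eq:sym}
x_{a,b}(z)=-z^nx_{b,a}(1/z),\qquad y_{a,b}(z)=z^ny_{b,a}(1/z).
\end{equation}
The lowest coefficients are
\[
c_1:=x_{-a}=\pm\frac{(2a-1)!}{(n+a+b)!\,(n+a-b)!},\qquad c_2:=y_a=\pm\frac1{(2a)!\,(n-a+b)!\,(n-a-b)!}.
\]
The highest ones, $c_3:=x_{n+b}$ and $c_4:=y_{n-b}$, are given by the same formulas with $a$ and $b$ exchanged. So $c_2/c_3=\pm\Gamma(n,a)$, and by \eqref{eq:fact}
\begin{equation}\label{eq:c}
v(c_i/c_j)=O(a^{1/3})\qquad(1\leq i,j\leq4).
\end{equation}

The polynomial $x\theta y-y\theta x-y^2=F\theta y-y\theta F$ has degree $2n$, constant term $2ac_1c_2$ and leading coefficient $-2bc_3c_4$. It vanishes to order at least $2n$ at $z=1$. So it equals $2ac_1c_2(z-1)^{2n}$, and
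\begin{equation}\label{eq:cc}
c_1c_2=-p\,c_3c_4.
\end{equation}
Put
\[
Y=\mat x{(z-1)(\theta x+y)}y{(z-1)\theta y},\qquad W=(z-1)^{-n-1}Y.
\]
The columns of $Y$ correspond to $F$ and $(z-1)\theta F$, and $\det Y=2ac_1c_2(z-1)^{2n+1}$. Hence they form a basis of the module of pairs $(x',y')$ with $x'+y'\log z\equiv0\pmod{(z-1)^{2n+1}}$.

\begin{lemma}\label{lem:matrix}
The restriction of $V_{n,\cL,\epsilon}$ to $G_\infty$ is $V(\epsilon A_n)$, where
\[
A_n=W(z)^{-1}\mat1{(1-p)\cL}0pW(z_1).
\]
\end{lemma}
\begin{proof}
Let $\ell_u=\log[p^\flat]\in B_{\rm st}$, with $N\ell_u=-1$. It is fixed by $G_\infty$, and its image in $B_{\rm dR}^+$ is $\log z$. The module $(B_{\rm st}\otimes D)^{N=0}$ has basis $e_2$, $e_1'=e_1+\ell_ue_2$, on which $\varphi=\epsilon p^n\diag(1,p)$. Thus $V_{\rm st}(D)$ is the space of sections of the bundle attached to this isocrystal, modified at $z=1$ by the lattice $\Fil^0(B_{\rm dR}\otimes D)$.

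We have $e_1+\cL e_2=e_1'+(\cL-\log z)e_2$. So in the coordinates $(e_2,e_1')$, a basis of the modified bundle over $B_{I_0}\otimes E$ is given by the columns of $(z-1)^{-2n-1}\left(\begin{smallmatrix}1&\cL\\0&1\end{smallmatrix}\right)Y$. The corresponding gluing matrix is
\[
\epsilon p^n\Big(\frac{z-1}{z_1-1}\Big)^{2n+1}Y(z)^{-1}\mat1{(1-p)\cL}0pY(z_1).
\]
The same computation in rank $1$ attaches $p(z-1)/(z_1-1)$ to $\chi^{-1}$. Dividing by its $n$-th power gives the lemma.
\end{proof}

\subsection{Convergence near $0$ and $\infty$}
Define $Q_n$ and $P_n$ by
\begin{equation}\label{eq:PQ}
W=(-1)^{n+1}\mat1{2H_n}01\mat{c_1z^{-a}}00{c_2z^a}Q_n=\mat1{-2H_n}01\mat{c_3z^b}00{c_4z^{-b}}P_n.
\end{equation}
They are invertible on $|z|<1$ and $|z|>1$ respectively. Let $C_0'$ be the circle $v(z)=(p-1)/4$, and $C_\infty'$ the circle $v(z)=-(p-1)/(4p)$.

\begin{lemma}\label{lem:conv}
Along the sequence of Thm.\ref{thm:limit}, $Q_n\to Q$ on $C_0$ and $C_0'$, and $P_n\to P$ on $C_\infty$ and $C_\infty'$.
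\end{lemma}
\begin{proof}
The operator $\theta$ does not increase Gauss norms. So for $Q_n$ it suffices to show that, on the disc $v(z)\geq(p-1)/4$,
\[
z^{-a}y/c_2\to h_\nu(\alpha,\beta;z),\qquad z^ay/c_1\to0,\qquad z^a(x-2H_ny)/c_1\to h_\nu(-\alpha,\beta;z).
\]
We have
\[
(s+1+a)(s+1-a)\,\Phi(s+1)=(s-n-b)(s-n+b)\,\Phi(s).
\]
Comparing polar parts, $z^{-a}y/c_2=h_n(a,b;z)$, and the terms of degree $<2a$ of $z^ax/c_1$ are those of $h_n(-a,b;z)$. These coefficients converge one by one, and they satisfy \eqref{eq:coef} by (G1). This proves the first limit, and the second follows by \eqref{eq:c}.

For the third, it remains to show that the terms $(x_i-2H_ny_i)z^{i+a}/c_1$, $i\geq a$, tend to $0$ uniformly. For $a\leq i\leq n-b$, the logarithmic derivative of $(s-i)^2\Phi(s)$ at $s=i$ gives
\[
x_i-2H_ny_i=y_i\big((H_{n+b-i}-H_n)+(H_{n-b-i}-H_n)-H_{i+a}-H_{i-a}\big).
\]
Suppose $a\leq i<8a$. The bracket has valuation $\geq-O(a^{1/3})$ by (G2), and $|y_i/c_2|\leq 9a$ by \eqref{eq:poch}. So the term has valuation at least $(p-1)a/2-O(a^{1/3})$.

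Suppose $i\geq8a$. If $i\leq n-b$, both the bracket and $y_i/c_2$ have absolute value at most $2n$. If $i>n-b$, then $y_i=0$, and $|x_i/c_3|\leq2b$ by \eqref{eq:sym} and \eqref{eq:poch}. By \eqref{eq:size} and \eqref{eq:c}, the term has valuation at least
\[
\tfrac94(p-1)a-2(p-1)a-O(a^{1/3}).
\]
Both bounds tend to $+\infty$, which proves the assertion on $Q_n$.

By \eqref{eq:sym}, the argument for $P_n$ is the same, with $a$ and $b$ exchanged and $1/z$ in place of $z$. The bounds are unchanged, since $b\cdot\frac{p-1}{4p}=a\cdot\frac{p-1}4$, and (G2) covers the required range $a+8b\leq 9b$.
\end{proof}

\subsection{Proof of Thm.\ref{thm:limit}}
Put $J=(p-1)a$, so that $z_1^a=p^Jz^b$. Put
\[
\lambda_n=\big((1-p)\cL+2(p+1)H_n\big)p^J\frac{c_2}{c_3},\qquad\mu_0=\frac{p^Jc_1}{\lambda_nc_3},\qquad\mu_\infty=\frac{p^{J+1}c_2}{\lambda_nc_4}.
\]
Since $\cL/H_n\to0$, we may pass to a subsequence on which $\lambda_n\to\pm\lambda$ and $\epsilon(-1)^{n+1}$ is constant. By \eqref{eq:c}, $\mu_0$ and $\mu_\infty$ have valuation $J+o(J)$. Substituting \eqref{eq:PQ} in Lem.\ref{lem:matrix} gives $A_n=(-1)^{n+1}P_n(z)^{-1}T_nQ_n(z_1)$, with
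\[
T_n=\lambda_n\mat{\mu_0z_1^{-2a}}10{\mu_\infty z^{2b}}=\mat10{\mu_\infty z^{2b}}1\Lambda_{\lambda_n}\mat10{\mu_0z_1^{-2a}}1.
\]
The second equality holds because $\det T_n=-p^2$, by \eqref{eq:cc}. Hence
\begin{equation}\label{eq:An}
A_n=(-1)^{n+1}(1+Z_\infty)\cdot P_n(z)^{-1}\Lambda_{\lambda_n}Q_n(z_1)\cdot\varphi(1+Z_0),
\end{equation}
where
\[
Z_\infty=\mu_\infty z^{2b}P_n^{-1}\mat0010P_n,\qquad Z_0=\mu_0z^{-2a}Q_n^{-1}\mat0010Q_n.
\]
These are Laurent series in $z$, on $|z|>1$ and $0<|z|<1$ respectively, and they have square zero. By Lem.\ref{lem:conv}, for $*\in\{0,\infty\}$,
\[
\|Z_*\|_{C_*}\leq p^{o(J)},\qquad\|Z_*\|_{C_*'}\leq p^{-J/2+o(J)}.
\]

We now remove the outer factors of \eqref{eq:An} by a change of basis. Let $g=1+Z_\infty^{>0}-Z_0^{<0}$, where the superscripts indicate which powers of $z$ are kept. This is a matrix of Laurent polynomials. We have
\[
g-(1+Z_\infty)=-Z_\infty^{\leq0}-Z_0^{<0}\ \text{ on }C_\infty,\qquad g-(1-Z_0)=Z_\infty^{>0}+Z_0^{\geq0}\ \text{ on }C_0.
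\]
The circles $C_0,C_0',C_\infty',C_\infty$ have increasing radii. So both right hand sides have norm at most $p^{-J/2+o(J)}$. It follows that $(1+Z_\infty)^{-1}g\to1$ on $C_\infty$ and $(1+Z_0)g\to1$ on $C_0$. In particular $\det g\to1$ on both circles, and $g$ is eventually invertible on $\cA_{I_0}$ by the maximum principle.

By \eqref{eq:An} and Lem.\ref{lem:conv}, $g^{-1}\epsilon A_n\varphi(g)$ converges on $C_\infty$ to $A(\nu,\alpha,\pm\lambda)$; note that $-\Lambda_\lambda=\Lambda_{-\lambda}$. The limit is \'etale by Prop.\ref{prop:hyp}. The theorem follows from Lem.\ref{lem:pert} and Lem.\ref{lem:matrix}. \qed

\section{Harmonic numbers and good pairs}\label{sec:harm}
In this section we show that most $n$ belong to a good pair, and that the triples $(n,a,\lambda(n,a))$ do not concentrate.

For $R\geq1$, let $\bP_R$ be the following probability measure: choose $r$ uniformly in $\{1,\dots,R\}$, then an integer $n$ uniformly in $[p^r,p^{r+1})$. The upper logarithmic density of a set $S$ is at most a constant (depending on $p$) times $\limsup_R\bP_R(S)$.

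We start from the congruence
\begin{equation}\label{eq:harm}
p^sH_n\equiv H_{\lfloor n/p^s\rfloor}\pmod{p\Z_p}\qquad(s\geq0).
\end{equation}
The next lemma is a variant of the recursion of Eswarathasan and Levine \cite{EL}.

\begin{lemma}\label{lem:harm}
Let $y\in\Q_p$ and $m\geq0$. The proportion of $n\in[p^m,p^{m+1})$ with $H_n\in y+p\Z_p$ is at most $(1-1/p)^m$.
\end{lemma}
\begin{proof}
If $H_n\in y+p\Z_p$, then $n'=\lfloor n/p\rfloor$ satisfies $H_{n'}\in py+p\Z_p$. Since $H_{pn'+1}-H_{pn'}$ is a unit, each $n'$ comes from at most $p-1$ solutions $n$. We conclude by induction on $m$.
\end{proof}

Let $R$ be large and $q=\lfloor\sqrt R\rfloor$. We call $n$ \emph{typical} if $r\geq2q$ and $v(n+j)\leq(\log R)^2$ for $-R^2\leq j\leq R^2$. The second condition depends only on the class of $n$ modulo $p^q$, which we just call the class of $n$. Given $r\geq2q$, this class is uniformly distributed. Hence $\bP_R(n\text{ is typical})\to1$.

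For typical $n$ and $a\leq2R+1$, the class of $n$ determines $\Gamma(n,a)$ up to a factor in $1+p^{\lfloor q/2\rfloor}\Z_p$. By \eqref{eq:poch},
\[
w(n,a):=(p-1)a+v(\Gamma(n,a))=(p-1)a+O((\log R)^2).
\]
Put $J(n)=-v(2(p+1)H_n)$, so that $v(\lambda(n,a))=w(n,a)-J(n)$.

\begin{proposition}\label{prop:exist}
For every $\varepsilon>0$ there is $K$ such that
\[
\liminf_R\bP_R\big((n,a)\text{ is $K$-good for some }a\big)\geq1-\varepsilon.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:harm} and Lem.\ref{lem:harm} with $y=0$, there is $K_1$ such that $r-K_1\leq J(n)\leq r$ with probability at least $1-\varepsilon/2-o(1)$. Let $n$ be typical with this property. For large $R$ we have $w(n,1)\leq J(n)<w(n,2R+1)$. So there is $a\leq2R$ with
\begin{equation}\label{eq:cross}
w(n,a)\leq J(n)<w(n,a+1).
\end{equation}
Then $(p-1)a\geq\sqrt R$, so (G2) holds. Condition (G3) holds if $K\geq K_1+1$. The formula for $\Gamma(n,a+1)/\Gamma(n,a)$ gives
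\[
w(n,a+1)-w(n,a)\leq\Delta(n,a):=p-1+\sum_{i=0}^p\big(v(n+a+b+1+i)+v(n-a-b-i)\big).
\]
So (G4) holds if $\Delta(n,a)\leq K$. Call $(n,a)$ \emph{bad} if $\Delta(n,a)>K$ or if $a$ violates (G1). It remains to bound the probability that \eqref{eq:cross} holds for a bad pair.

Let $\mathbb E$ denote $p^{-q}$ times the sum over typical classes. For each $a$ we have $\mathbb E(\Delta^2)=O(1)$, hence $\mathbb E(1_{\Delta>K})=O(K^{-2})$. Counting non-zero multiples of powers of $p$, the number of $a\leq2R$ violating (G1) is at most
\[
\sum_{i\in\Z}2(4pR+|i|_\infty)\,p^{-K-\sqrt{|i|_\infty}}=O(Rp^{-K}).
\]
Given $a$ and the class of $n$, \eqref{eq:cross} leaves at most $\Delta(n,a)+K_1$ values for $r$. By Cauchy-Schwarz, the probability in question is at most
\[
\frac1R\sum_{a\leq2R}\mathbb E\big((\Delta+K_1)1_{\rm bad}\big)=O\big((1+K_1)(K^{-2}+p^{-K})^{1/2}\big).
\]
This is less than $\varepsilon/2$ for large $K$.
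\end{proof}

\begin{proposition}\label{prop:spread}
For every $K$ there is $C_K$ with the following property. For every compact open $U\subset\Z_p^2$ and every ball $B=y+p^m\Z_p\subset\Q_p$ with $m\geq0$,
\[
\limsup_R\bP_R\big((n,a,\lambda(n,a))\in U\times B\text{ for some $K$-good }(n,a)\big)\leq C_K\operatorname{vol}(U)(1-1/p)^m.
\]
\end{proposition}
\begin{proof}
We may assume $n$ typical, and $a\leq2R$ by \eqref{eq:size}. There are at most $(2+o(1))Rp^q\operatorname{vol}(U)$ choices for $a$ and the class of $n$. For each choice, (G3) and (G4) leave $O_K(1)$ values for $r$. A given value of $r$ together with a given class has probability $1/(Rp^q)$.

Fix $a$, $r$ and the class. Then $\lambda(n,a)/H_n$ has valuation $r+O_K(1)$, and is known up to a factor in $1+p^{\lfloor q/2\rfloor}\Z_p$. So for large $R$, the condition $\lambda(n,a)\in B$ forces $p^{r-m'}H_n$ into one coset of $p\Z_p$, where $m'=m-O_K(1)$. We may assume $m'\geq 0$. The integer $\lfloor n/p^{r-m'}\rfloor$ is uniform in $[p^{m'},p^{m'+1})$ and independent of the class of $n$. By \eqref{eq:harm} and Lem.\ref{lem:harm}, the condition has conditional probability at most $(1-1/p)^{m'}$. The proposition follows.
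\end{proof}

\section{Non-vanishing of $\cL$-invariants}\label{sec:glob}
We now combine the local results with two properties of the Hecke algebra: its dimension, and its finiteness over the local traces.

\subsection{The Hecke algebra}
For $f\in\cF_{2n+2}$, let $\rho_f$ be the associated representation of $\operatorname{Gal}(\overline\Q/\Q)$, twisted by a power of $\chi$ so that $\det\rho_f=\chi^{-1}$. By \cite{Sa},
\[
\rho_f|_{G_p}\cong V_{n,\cL,\epsilon}\quad\text{for some $\epsilon$, with }\cL=\pm\cL(f).
\]
The sign depends on conventions and plays no role.

Let $\widehat H$ be the compactly supported completed $H^1$ of the modular curves of tame level $N$, with coefficients in $\Q_p$. It is an admissible unitary Banach representation of $\mathrm{GL}_2(\Q_p)$. Its Hecke algebra is a finite product of complete noetherian local rings and carries a $2$-dimensional pseudo-representation (cf.\ \cite[\S6.1]{Pa2}). Each $\rho_f$ defines a point $x_f$ of this algebra. Let $\bT$ be its quotient by the intersection of the $\ker x_f$, for $f\in\bigcup_k\cF_k$. The ring $\bT$ is topologically generated by traces.

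Let $X$ be the rigid generic fibre of $\operatorname{Spf}\bT$. For $x\in X(\Qb)$, denote by $t_x$ the restriction to $G_\infty$ of the trace at $x$.

\begin{lemma}\label{lem:dim}
$\dim X\leq2$.
\end{lemma}
\begin{proof}
Every irreducible component contains a point $x_f$. The tangent space at $x_f$ embeds in the classes of $H^1(\Q,\ad^0\rho_f)$ unramified outside $Np$. The form $f$ is Steinberg at $p$, so it has no CM, and the Bloch-Kato Selmer group of $\ad^0\rho_f$ vanishes by Newton-Thorne \cite[Thm.B]{NT}. At each $\ell\mid Np$, the Weil-Deligne representation is generic, so $H^0(\Q_\ell,\ad^0\rho_f(1))=0$. By duality and the Euler characteristic formula, the quotient of $H^1(\Q_\ell,\ad^0\rho_f)$ by its Bloch-Kato subgroup has dimension $0$ for $\ell\neq p$, and $3-1=2$ for $\ell=p$.
\end{proof}

\begin{proposition}\label{prop:finite}
$\bT$ is finite over its closed subalgebra $\bT_\infty$ generated by the traces of elements of $G_\infty$.
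\end{proposition}
\begin{proof}
We may extend scalars and replace $\bT$ by a local factor. Let $R^{\rm ps}$ be the corresponding pseudo-deformation ring of $G_p$ with determinant $\chi^{-1}$.

\textbf{Step 1:} \emph{$\bT$ is finite over $R^{\rm ps}$.}
We recall the argument of Pan (\cite[\S3.5]{Pa1}, \cite[\S6]{Pa2}), which applies to all $p$ by Pa\v sk\=unas-Tung \cite{PT}. By Breuil and Colmez \cite{Br,Co2}, the $x_f$-eigenspace of $\widehat H\otimes E$ contains, for large $E$, the irreducible Banach representation $\Pi_f$ attached to $\rho_f|_{G_p}$. The $\Pi_f$ have the same central character and lie in the same block $\mathfrak B$. Let $\Pi$ be the smallest closed subrepresentation of $\widehat H$ containing them all after extension of scalars. Then $\bT$ acts faithfully on $\Pi$.

By \cite[Thm.1.2]{PT}, $R^{\rm ps}$ maps to the centre of $\mathfrak B$, compatibly with Colmez's functor. The resulting action agrees with the action through $R^{\rm ps}\to\bT$ on each $\Pi_f$, hence on $\Pi$. Let $P_{\mathfrak B}$ be the projective generator of the dual category, and $\Pi^d$ the dual of the unit ball of $\Pi$. By admissibility, $\mathsf m=\Hom(P_{\mathfrak B},\Pi^d)$ is finitely generated over $\operatorname{End}(P_{\mathfrak B})$. The latter is finite over $R^{\rm ps}$ by \cite[Thm.1.3]{PT}. As $\bT$ embeds in $\operatorname{End}_{R^{\rm ps}}(\mathsf m)$, it is finite over $R^{\rm ps}$.

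\textbf{Step 2.} Suppose $\bT$ is not finite over $\bT_\infty$. By Nakayama's lemma, $\bT$ has a quotient which is a $1$-dimensional domain of characteristic $p$, in which the traces of $G_\infty$ lie in a finite field. This gives a continuous semi-simple representation $\rho$ of $G_p$ over a local field of characteristic $p$, with only finitely many characteristic polynomials on $G_\infty$. We show that $\rho(G_p)$ is finite, which contradicts Step 1.

The group $G_0=G_\infty\cap\ker\chi$ is normal in $G_p$. So $\rho|_{G_0}$ is semi-simple, and it has finite image by Burnside's trace argument. Choose an open subgroup $G'\subset G_p$ with $\rho(G')\cap\rho(G_0)=1$. Choose $g_1\in G'\cap\ker\chi$ with non-trivial image in $\ker\chi/G_0\cong\Z_p$, and $g_2\in G'\cap G_\infty$ such that $\chi(g_2)$ is an integer $m>1$. Then $g_2g_1g_2^{-1}g_1^{-m}\in G_0\cap G'$, so $\rho(g_1)$ is conjugate to $\rho(g_1)^m$. Thus the eigenvalues of $\rho(g_1)$, like those of $\rho(g_2)$, are roots of unity. In characteristic $p$, both matrices therefore have finite order. Since $G_0\,\overline{\langle g_1\rangle}\,\overline{\langle g_2\rangle}$ is open in $G_p$, the image $\rho(G_p)$ is finite.
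\end{proof}

Let $X^{\rm irr}\subset X$ be the open subspace where the global pseudo-representation is absolutely irreducible. Its $\Qb$-points are covered by countably many affinoids $X_j$, over finite extensions of $\Q_p$, on which the pseudo-representation comes from a family of representations. By \cite{Se}, the discriminant $\sigma$ of the Sen polynomial at $p$ is an analytic function on each $X_j$. For $f\in\cF_{2n+2}$ we have $\sigma(x_f)=(2n+1)^2$.

For a generic pair $(\nu,\alpha)$, put
\[
S_{\nu,\alpha}=\big\{\lambda\in\Q_p^\times\ \big|\ \tau(\nu,\alpha,\lambda)=t_x\text{ for some }x\in X^{\rm irr}(\Qb)\text{ with }\sigma(x)=(2\nu+1)^2\big\}.
\]

\begin{corollary}\label{cor:limit}
In the situation of Thm.\ref{thm:limit}, suppose each $V_{n,\cL,\epsilon}$ is $\rho_f|_{G_p}$ for some $f\in\cF_{2n+2}$. Then $\lambda$ or $-\lambda$ lies in $S_{\nu,\alpha}$.
\end{corollary}
\begin{proof}
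By Thm.\ref{thm:limit}, along a subsequence the restrictions $x_f|_{\bT_\infty}$ converge uniformly to a homomorphism $\bT_\infty\to\Z_p$. By Prop.\ref{prop:finite} and continuity of the roots of monic polynomials, a further subsequence of the $x_f$ converges to a point $x\in X(\Qb)$, with $t_x=\tau(\nu,\alpha,\pm\lambda)$. This point lies in $X^{\rm irr}$ by Prop.\ref{prop:hyp}(1), and $\sigma(x)=(2\nu+1)^2$ by continuity.
\end{proof}

\begin{proposition}\label{prop:count}
For all but countably many $\nu\in\Z_p$, there are only countably many $\alpha$ such that $(\nu,\alpha)$ is generic and $S_{\nu,\alpha}$ is uncountable.
\end{proposition}
\begin{proof}
Exclude the countably many $\nu$ for which $\sigma=(2\nu+1)^2$ identically on an irreducible component of some $X_j$. By Lem.\ref{lem:dim}, the locus $\sigma=(2\nu+1)^2$ in each $X_j$ then has dimension $\leq1$. There are countably many fields $E$. So the $\Qb$-points of these loci are covered by a countable set together with countably many sets $\delta_i(\mathcal O_{E_i})$, where $\delta_i$ is a morphism from the closed unit disc over $E_i$ to $X$. For $\alpha$ with $(\nu,\alpha)$ generic, put
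\[
O_{i,\alpha}=\big\{s\in\mathcal O_{E_i}\ \big|\ t_{\delta_i(s)}=\tau(\nu,\alpha,\lambda)\text{ for some }\lambda\in E_i^\times\big\}.
\]

Suppose $S_{\nu,\alpha}$ is uncountable. We claim that some $O_{i,\alpha}$ has non-empty interior. By Lem.\ref{lem:pert}, $\Q_p^\times$ is covered by countably many closed discs on which all the functions $\lambda\mapsto\tau(\nu,\alpha,\lambda)(g)$ are analytic. By Prop.\ref{prop:hyp}(2), each point of $X$ accounts for at most two values of $\lambda$. Hence for one such disc and one $i$, the equations
\[
\tau(\nu,\alpha,\lambda)(g)=t_{\delta_i(s)}(g)\qquad(g\in G_\infty)
\]
define a reduced closed subspace of a bidisc with uncountably many $E_i$-points. Its projection to the coordinate $s$ has finite fibres. So it has dimension $1$, and the projection is \'etale outside a finite set. The inverse function theorem at an $E_i$-point outside this set proves the claim.

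By Prop.\ref{prop:hyp}(2), $O_{i,\alpha}$ and $O_{i,\alpha'}$ are disjoint unless $\alpha'\in\pm\alpha+\Q$. A family of disjoint non-empty open subsets of $\mathcal O_{E_i}$ is countable, and the proposition follows.
\end{proof}

\subsection{Proof of the main theorem}
For $C>0$, let $\mathcal B_C$ be the set of $n\geq1$ such that $v(\cL(f))\geq C-\log_pn$ for some $f\in\cF_{2n+2}$. This includes the case $\cL(f)=0$.

\begin{theorem}\label{thm:main}
The upper logarithmic density of $\mathcal B_C$ tends to $0$ as $C\to\infty$.
\end{theorem}

This implies Thm.\ref{thm:intro}: for every $C$, all but finitely many of the weights $2n+2$ violating that theorem have $n\in\mathcal B_C$.

\begin{proof}
Let $\mathcal G_K$ be the set of $n$ belonging to a $K$-good pair, and choose such a pair $(n,a(n))$ for each $n\in\mathcal G_K$. By Prop.\ref{prop:exist}, it suffices to show that, for every $K$,
\[
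\lim_{C\to\infty}\limsup_R\bP_R(\mathcal B_C\cap\mathcal G_K)=0.
\]
Suppose not. The sets $\mathcal B_C$ decrease, so there are $\delta>0$ and integers $R_C\to\infty$, for $C=1,2,\dots$, such that
\[
\bP_{R_C}\big(\mathcal B_C\cap\mathcal G_K\cap[C,\infty)\big)\geq\delta.
\]
Restrict $\bP_{R_C}$ to this set, and push it forward by $n\mapsto(n,a(n),\lambda(n,a(n)))$ to the compact space
\[
\Z_p^2\times\{\lambda\in\Q_p\mid-K\leq v(\lambda)\leq K\}.
\]
Let $\mu$ be a weak limit of a subsequence of these measures. It has mass at least $\delta$.

By Prop.\ref{prop:spread}, $\mu(U\times B)\leq C_K\operatorname{vol}(U)(1-1/p)^m$ for every compact open $U$ and every ball $B$ of radius $p^{-m}$. Hence $\mu$ disintegrates over the Haar measure of $\Z_p^2$ as
\[
\mu=\int\mu_{\nu,\alpha}\,d\nu\,d\alpha,
\]
and for almost all $(\nu,\alpha)$ we have $\mu_{\nu,\alpha}(B)\leq C_K(1-1/p)^m$ for all such balls. So almost every $\mu_{\nu,\alpha}$ has no atoms.

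On the other hand, each point $(\nu,\alpha,\lambda)$ in the support of $\mu$ is a limit of triples attached to integers $n\in\mathcal B_C\cap\mathcal G_K$ with $n\geq C$ and $C\to\infty$. By (G3), the corresponding forms satisfy $|\cL(f)/H_n|\leq p^{K-C}\to0$. If $1,\nu,\alpha$ are linearly independent over $\Q$, which holds almost everywhere, then Cor.\ref{cor:limit} gives $\lambda\in\pm S_{\nu,\alpha}$.

By Prop.\ref{prop:count}, for almost all $\nu$ and then almost all $\alpha$, the measure $\mu_{\nu,\alpha}$ is therefore carried by a countable set. Having no atoms, it is zero. By Fubini's theorem $\mu=0$, a contradiction.
\end{proof}

\begin{thebibliography}{BDGP}
\bibitem[An]{An} J.~An, \emph{Slope distributions of $\cL$-invariants for modular forms}, arXiv:2411.03278.
\bibitem[BDGP]{BDGP} K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain, G.~Philibert, \emph{Une preuve de la conjecture de Mahler-Manin}, Invent. Math. 124 (1996).
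\bibitem[BLL]{BLL} J.~Bergdall, B.~Levin, T.~Liu, \emph{Reductions of $2$-dimensional semistable representations with large $\cL$-invariant}, J. Inst. Math. Jussieu 22 (2023).
\bibitem[BP]{BP} J.~Bergdall, R.~Pollack, \emph{New phenomena arising from $\cL$-invariants of modular forms}, arXiv:2407.17411.
\bibitem[Br]{Br} C.~Breuil, \emph{S\'erie sp\'eciale $p$-adique et cohomologie \'etale compl\'et\'ee}, Ast\'erisque 331 (2010).
\bibitem[BM]{BM} C.~Breuil, A.~M\'ezard, \emph{Multiplicit\'es modulaires et repr\'esentations de $\mathrm{GL}_2(\Z_p)$ et de $\mathrm{Gal}(\Qb/\Q_p)$ en $\ell=p$}, Duke Math. J. 115 (2002).
\bibitem[CS]{CS} F.~Calegari, N.~Talebizadeh Sardari, \emph{Vanishing Fourier coefficients of Hecke eigenforms}, Math. Ann. 381 (2021).
\bibitem[Co1]{Co1} P.~Colmez, \emph{Invariants $\cL$ et d\'eriv\'ees de valeurs propres de Frobenius}, Ast\'erisque 331 (2010).
\bibitem[Co2]{Co2} P.~Colmez, \emph{La s\'erie principale unitaire de $\mathrm{GL}_2(\Q_p)$}, Ast\'erisque 330 (2010).
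\bibitem[Co3]{Co3} P.~Colmez, \emph{La conjecture de Birch et Swinnerton-Dyer $p$-adique}, Ast\'erisque 294 (2004).
\bibitem[EL]{EL} A.~Eswarathasan, E.~Levine, \emph{$p$-integral harmonic sums}, Discrete Math. 91 (1991).
\bibitem[FF]{FF} L.~Fargues, J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
\bibitem[GP]{GP} H.~Gao, L.~Poyeton, \emph{Locally analytic vectors and overconvergent $(\varphi,\tau)$-modules}, J. Inst. Math. Jussieu 20 (2021).
\bibitem[Gr]{Gr} R.~Greenberg, \emph{Trivial zeros of $p$-adic $L$-functions}, Contemp. Math. 165 (1994).
\bibitem[Ke]{Ke} K.~Kedlaya, \emph{Slope filtrations for relative Frobenius}, Ast\'erisque 319 (2008).
\bibitem[Ki]{Ki} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, Progr. Math. 253 (2006).
\bibitem[Ma]{Ma} B.~Mazur, \emph{On monodromy invariants occurring in global arithmetic, and Fontaine's theory}, Contemp. Math. 165 (1994).
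\bibitem[NT]{NT} J.~Newton, J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[Pa1]{Pa1} L.~Pan, \emph{The Fontaine-Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Pa2]{Pa2} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).
\bibitem[PT]{PT} V.~Pa\v sk\=unas, S.-N.~Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\mathrm{GL}_2(\Q_p)$}, Forum Math. Sigma 9 (2021).
\bibitem[Sa]{Sa} T.~Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent. Math. 129 (1997).
\bibitem[Se]{Se} S.~Sen, \emph{The analytic variation of $p$-adic Hodge structure}, Ann. of Math. 127 (1988).
\end{thebibliography}
\end{document}
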